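\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\Sz}{Sz}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fS}{\mathfrak S}
\newcommand{\oG}{\overline G}
\newcommand{\wS}{\widehat S}
\newcommand{\bG}{\mathbf G}
\newcommand{\bM}{\mathbf M}
\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
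\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Torsion endo-trivial modules for arbitrary finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p>0$, let $G$ be a finite group, and let $K(G)$ be the group of trivial source endo-trivial $kG$-modules. For $p=2$ we determine $K(G)$, and hence the torsion subgroup of the group of endo-trivial modules, for every $G$. For odd $p$ we obtain the corresponding classification, except that for $p\in\{5,7\}$ we leave $K$ unevaluated on the covers of three groups of Lie type. In particular, if $G$ has $p$-rank at least $3$ and no strongly $p$-embedded subgroup, then $K(G)$ consists of one-dimensional modules, unless $p=3$ and $G/O_{3'}(G)$ is $J_3$ or $J_3.2$. The proofs rest on a reduction to quasi-simple groups which is valid at every prime.
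\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p$, and let $G$ be a finite group with a Sylow $p$-subgroup $P\neq1$. A $kG$-module $V$ is \emph{endo-trivial} when $\End_k(V)$ is the direct sum of the trivial module and a projective module. Up to projective summands, these modules form a finitely generated abelian group $T(G)$ under tensor product. Its torsion-free rank is known \cite{CMN06}. The difficult part of its torsion subgroup $TT(G)$ is
$$K(G)=\ker\big(\Res^G_P:T(G)\longrightarrow T(P)\big),$$
the group of trivial source endo-trivial modules. It contains the group $X(G)$ of one-dimensional modules.

Koshitani and Lassueur studied $K(G)$ for $p=2$ and $P$ a four-group, dihedral or semi-dihedral \cite{KL15,KL16,KL22}. Lassueur and Th\'evenaz \cite{LT17} extended their method to a reduction to central $p'$-extensions of $G/O_{p'}(G)$. The group $K(G)$ is also known for $p$-solvable groups \cite{CMT11,NR12}, for alternating and sporadic groups and their covers \cite{CMN09,CHM10,LM15a,LM15b,Cr21}, for groups of Lie type in defining characteristic \cite{CMN06}, and for linear groups \cite{CMN16}. Grodal \cite{Gr23} expressed $K(G)$ in terms of $p$-local subgroups, and suggested that one might pass from simple groups to arbitrary ones. Here we carry out this passage and evaluate the result.

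Our first theorem holds for all $p$. It may be compared with Robinson's reduction for simple endo-trivial modules \cite{Ro11}. Part (a) is a reformulation of \cite[Theorem 4.4(a)]{KL16}.

\begin{thm}\label{Red}
Let $G$ have $p$-rank at least $2$ and no strongly $p$-embedded subgroup. Put $H:=O_{p'}(G)$, $\oG:=G/H$ and $G^*:=G/[G,H]$.
\begin{enumerate}[\rm(a)]
\item Inflation is an isomorphism $K(G^*)\to K(G)$.
\item If $\oG$ is not almost simple, then $K(G)=X(G)$.
\item Let $\oG$ be almost simple with socle $S$, and let $E$ be the unique component of $G^*$. Then restriction embeds $K(G)/X(G)$ in the group $K(E)^G$ of $G$-invariant elements of $K(E)$. This embedding is onto if $p\nmid|\oG:S|$ and $\mathrm H^2(\oG/S,k^\times)=1$.
\end{enumerate}
\end{thm}

Put $G_0:=\langle N_G(Q)\mid 1\ne Q\le P\rangle$. This group has no strongly $p$-embedded subgroup, and $K(G)\cong K(G_0)$. So excluding such subgroups costs no generality.

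Our main theorem removes from \cite[Theorem 1.2]{KL16} every assumption on the Sylow $2$-subgroup.

\begin{thm}\label{Main}
Let $p=2$, let $G$ be any finite group of even order, and put $H:=O_{2'}(G)$ and $\oG:=G/H$.
\begin{enumerate}[\rm(a)]
\item If $G$ has a strongly $2$-embedded subgroup, then $K(G)\cong X(G_0)$. Here $G_0=C_G(\Omega_1(P))$ if $G$ has $2$-rank one, and $G_0=HN_G(P)$ otherwise.
\item If $\oG$ is almost simple with socle $\PSL(2,q)$ of odd index, where $5<q\equiv\pm3\pmod 8$, then $K(G)\cong X(G)\oplus\IZ/3\IZ$.
\item If $\oG\cong\fA_6$ or $M_{10}$, then $K(G)\cong X(H/[G,H])$. The index $|K(G):X(G)|$ is $3$ if $H\cap[G,G]\neq[G,H]$, and is $1$ otherwise.
\item In all other cases $K(G)=X(G)$.
\end{enumerate}
\end{thm}

\begin{rem}
Part (b) is \cite[Theorem 1.5(d)]{KL16}. In (c), the bound $3$ follows from \cite{KL16,LT17,KL22}, and our criterion decides between the two alternatives of \cite[Theorem 1.2(b)]{KL16}. For $G=C_9*3.\fA_6$ it gives $K(G)\cong\IZ/9\IZ$, as was found by computer in \cite{KL16}.
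\end{rem}

\begin{cor}
If $p=2$, then $TT(G)\cong K(G)\oplus TT(P)$ with $K(G)$ as in Theorem~\ref{Main}. Hence the abelian group $T(G)$ is known for every finite group $G$.
\end{cor}

\begin{proof}
The group $TT(P)$ is trivial unless $P$ is cyclic, generalised quaternion or semi-dihedral. In these cases it is a known $2$-group onto which $TT(G)$ restricts \cite{MT07,CMT13}. Since $K(G)\le X(N_G(P))$ has odd order, the extension splits.
\end{proof}

The same method applies to odd primes.

\begin{thm}\label{Odd}
Let $p$ be odd and let $G$ have no strongly $p$-embedded subgroup. Then $K(G)=X(G)$, unless $\oG:=G/O_{p'}(G)$ is almost simple with socle $S$ as in one of the following cases.
\begin{enumerate}[\rm(a)]
\item $S=\fA_n$ with $2p<n<3p$. Then $K(G)/X(G)$ is $\IZ/4\IZ$ if $\oG=\fA_{2p+1}$, and $\IZ/2\IZ$ otherwise.
\item $p=3$, $S=\PSL^\eps(3,q)$ with $q>4$ and $(q-\eps)_3=3$, and $3\nmid|\oG:S|$. Then $K(G)/X(G)$ is $(\IZ/2\IZ)^2$ if $N_G(P)/C_G(P)\cong Q_8$, and $\IZ/2\IZ$ otherwise.
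\item $p$ divides $|\oG:S|$, and $(p,S)$ is $(5,\Sp(4,2^5))$, $(7,G_2(2^7))$, $(13,{}^2F_4(2^{13}))$ or $(7,{}^2G_2(3^7))$. Then $|K(G):X(G)|$ is $2$, $2$, $2$ or $3$, respectively.
\item $(p,S)$ occurs in the table below. Then $K(G)/X(G)\cong K(E)^G$, with $E$ as in Theorem~\ref{Red}.
\end{enumerate}
$$\begin{array}{c|l|l}
p&\text{sporadic}&\text{Lie type}\\ \hline
3&M_{22},\ M_{23},\ J_2,\ J_3,\ HS,\ Ru&\\
5&J_2,\ HS,\ Suz,\ He,\ Co_3,\ Co_2,\ Fi_{23}&\Sp(8,2),\ F_4(2),\ {}^2E_6(2)\\
7&Th,\ B&F_4(2)
\end{array}$$
\end{thm}

For the sporadic entries, $K(E)$ and the action of outer automorphisms were determined by Craven \cite{Cr21}. For the four entries of Lie type, where $|P|=p^2$, we do not evaluate $K(E)$. This finite calculation is what is missing from a complete answer at all primes.

\begin{cor}\label{Rank}
Let $p$ be any prime, and let $G$ have $p$-rank at least $3$ and no strongly $p$-embedded subgroup. Then $K(G)=X(G)$, unless $p=3$ and $G/O_{3'}(G)\cong J_3$ or $J_3.2$, in which case $|K(G):X(G)|=2$.
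\end{cor}

We use Grodal's description of $K(G)$, a theorem of Navarro and Robinson, and the classification of finite simple groups. For sporadic groups we rely on Craven's partly computer-assisted results. The technique of showing that generators of a Sylow normaliser act trivially by placing them in other local subgroups comes from \cite{CMN16,CT15}. A determination of $K$ for groups of Lie type by Carlson, Grodal, Mazza and Nakano, using $\Phi_e$-local methods, was announced in \cite{Gr23,Cr21}. We know of no published version. Our results on those groups will overlap with it, but do not depend on it.

Notation and quoted results are in \S\S2--3. Theorem~\ref{Red} is proved in \S4, and \S5 contains three lemmas valid at all primes. We treat $p=2$ in \S\S6--7 and odd $p$ in \S\S8--9.

\section{Notation}

Throughout, $P$ is a Sylow $p$-subgroup of the group under discussion, and $\oG:=G/O_{p'}(G)$. A \emph{character} is a homomorphism to $k^\times$, and we identify $X(G)$ with the group of characters. We write $n_p$ for the $p$-part of $n$. The sign $\eps=\pm1$ distinguishes untwisted from twisted types, so that $\SL^{-1}=\SU$. Names of groups and classes follow \cite{Atlas}.

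For a non-abelian simple group $S$, let $\wS$ be its largest perfect central extension by a $p'$-group. If $E$ is any such extension, then inflation embeds $K(E)$ in $K(\wS)$.

If $S$ is of Lie type in characteristic $r$, we write $S=L/Z(L)$ with $L=\bG^F$, where $\bG$ is simple and simply connected and $F$ is a Steinberg endomorphism. We put $S^\circ:=L/O_p(Z(L))$. The groups $\Sp(4,2)'$, $G_2(2)'$ and ${}^2G_2(3)'$ are regarded as $\PSL(2,9)$, $\PSU(3,3)$ and $\PSL(2,8)$. The Tits group is counted as sporadic.

\section{Preliminary results}

\subsection{Endo-trivial modules}

A \emph{local character} of $G$ is a family $\chi=(\chi_Q)$ of characters $\chi_Q\in X(N_G(Q))$, indexed by the non-trivial $p$-subgroups $Q$, such that
\begin{enumerate}
\item[\textbf{(L1)}] $\chi_{Q^g}(x^g)=\chi_Q(x)$ for all $g\in G$ and $x\in N_G(Q)$;
\item[\textbf{(L2)}] $\chi_Q=\chi_R$ on $N_G(Q)\cap N_G(R)$ whenever $Q\le R$.
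\end{enumerate}

\begin{thm}[{\cite[Theorems A and D]{Gr23}}]
Sending $[V]$ to the family of characters afforded by the Tate cohomology groups $\widehat{\mathrm H}{}^0(Q,V)$ is an isomorphism from $K(G)$ to the group of local characters of $G$.
\end{thm}

We identify these two groups and write them multiplicatively. Restriction and conjugation of modules become the evident operations on families.

\begin{lem}\label{Basic}
Let $\chi\in K(G)$, and let $Q,R$ be non-trivial $p$-subgroups.
\begin{enumerate}[\rm(a)]
\item If $\langle Q,R\rangle$ is a $p$-group, then $\chi_Q=\chi_R$ on $N_G(Q)\cap N_G(R)$.
\item The character $\chi_Q$ is trivial on each subgroup of $N_G(Q)$ which is perfect or is generated by $p$-elements.
\item If $Q\le P$ and $N_G(P)\le N_G(Q)$, then $\chi$ is determined by $\chi_Q$. In particular, $K(G)=X(G)$ if $O_p(G)\ne1$.
\item All $\chi_Q$ agree on a central $p'$-subgroup $Z$. If they are trivial on $Z$, then $\chi$ is inflated from $G/Z$.
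\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from (L2), and (b) is clear. The indecomposable module $V$ in the class $\chi$ is the Green correspondent of $\chi_P$, which gives (c). Part (d) holds because $Z$ acts on $V$ by scalars.
\end{proof}

We shall use this lemma constantly, often without reference.

\begin{lem}[{\cite[Theorem 5.1]{CT15}, \cite[\S2]{Cr21}}]\label{Square}
Let $P\cong C_p\times C_p$. A character of $N_G(P)$ has the form $\chi_P$ with $\chi\in K(G)$ if and only if it is trivial on $N_G(P)\cap O^{p'}(N_G(Q))$ for every $Q<P$ of order $p$.
\end{lem}

\begin{thm}[\cite{CMT11,NR12}]\label{NR}
If $G$ is $p$-nilpotent of $p$-rank at least $2$, then $K(G)=X(G)$.
\end{thm}

\subsection{Strongly $p$-embedded subgroups}

The group $G$ has a strongly $p$-embedded subgroup exactly when $G_0\neq G$, or equivalently when the poset of non-trivial $p$-subgroups is disconnected. Moreover $K(G)\cong K(G_0)$ by \cite[Lemma 2.7]{MT07}. If the $p$-rank is one, then $G_0=N_G(\Omega_1(P))$, so $K(G)\cong X(G_0)$.

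\begin{lem}\label{SE}
Let $G$ have $p$-rank at least $2$. Then $G$ has a strongly $p$-embedded subgroup if and only if $\oG$ has one. This requires $\oG$ to be almost simple. If its socle $S$ has $p'$-index, it is equivalent to $S$ having one.
\end{lem}

\begin{proof}
By coprime action $O_{p'}(G)\le G_0$, so $G_0$ is the preimage of $(\oG)_0$. If $O_p(\oG)\ne1$, then $(\oG)_0=\oG$. If $\oG$ has at least two components, then each centralises a non-trivial subgroup of $P$, and the Frattini argument gives $(\oG)_0=\oG$. In the last assertion, $S$ and $\oG$ have the same $p$-subgroups.
\end{proof}

\begin{thm}[{\cite{Be71}, \cite[Theorem 7.6.1]{GLS}}]\label{SElist}
The simple groups with non-cyclic Sylow $p$-subgroups and a strongly $p$-embedded subgroup are those of Lie rank one in characteristic $p$, the groups $\fA_{2p}$ for odd $p$, and
\begin{gather*}
\PSL(3,4),\ M_{11}\ \ (p=3);\qquad {}^2F_4(2)',\ McL,\ Fi_{22}\ \ (p=5);\\
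J_4\ \ (p=11).
\end{gather*}
The groups $\Aut(\PSL(2,8))$ for $p=3$ and $\Aut(\Sz(32))$ for $p=5$ also have strongly $p$-embedded subgroups. If $p=2$ and $G\ne G_0$ has $2$-rank at least $2$, then $G_0=O_{2'}(G)N_G(P)$.
\end{thm}

\subsection{Simple groups}

By \cite[Theorem 2.2.7]{GLS}, a simply connected group $\bG^F$ is perfect unless it is one of
\begin{equation}\label{Small}
\begin{gathered}
\SL(2,2),\ \SL(2,3),\ \SU(3,2),\ \Sp(4,2),\\ G_2(2),\ \Sz(2),\ {}^2G_2(3),\ {}^2F_4(2).
\end{gathered}
\end{equation}
For $S$ of Lie type in characteristic $r$, we have $\wS/Z_e=S^\circ$ for a central $r$-subgroup $Z_e$. By \cite[\S6.1]{GLS}, $Z_e=1$ unless $r\ne p$ and $S$ is one of
\begin{equation}\label{Exc}
\begin{array}{ll}
r=3:&\PSL(2,9),\ \PSU(4,3),\ \Omega(7,3),\ G_2(3);\\
r=2:&\PSL(2,4),\ \PSL(3,2),\ \PSL(3,4),\ \PSL(4,2),\\
&\PSU(4,2),\ \Sz(8),\ \Sp(6,2),\ \PSU(6,2),\\
&\Omega^+(8,2),\ G_2(4),\ F_4(2),\ {}^2E_6(2).
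\end{array}
\end{equation}

An element $\chi\in K(S^\circ)$ yields a character $\chi_Q$ of $N_L(Q)$ for each non-central $p$-subgroup $Q$ of $L$. Lemma~\ref{Basic}(a)--(c) then apply to these characters.

\begin{thm}[{\cite[Theorem 1.1]{Cr21}}]\label{Spor}
Let $S$ be sporadic with non-cyclic Sylow $p$-subgroups. Then $K(\wS)=1$ unless $p$ is odd and $(p,S)$ occurs in Theorem~\ref{Odd}(d) or Theorem~\ref{SElist}. The sporadic groups in Theorem~\ref{Odd}(d) have $p$-rank $2$, except for $J_3$, for which $K(J_3)\cong\IZ/2\IZ$.
\end{thm}

\begin{thm}[\cite{Ko05}]\label{Kon}
Let $p=2$, and let $S$ be $\fA_n$ with $n\geq6$ or a simple group of Lie type over a field of odd order $q$. Let $t$ be the number of non-zero binary digits of $n$. Then $N:=N_S(P)$ equals $P$ outside the following cases:
\begin{enumerate}
\item[\textbf{(N1)}] $S=\PSL(2,q)$, $q\equiv\pm3\pmod8$, and $N\cong\fA_4$;
\item[\textbf{(N2)}] $S={}^2G_2(q)$ and $N\cong 2^3{:}7{:}3$;
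\item[\textbf{(N3)}] $S=\PSp(2n,q)$, $n\ge2$, $q\equiv\pm3\pmod8$, and $|N:P|=3^t$;
\item[\textbf{(N4)}] $S=\PSL^\eps(n,q)$, $n\ge3$, and $|N:P|=((q-\eps)_{2'})^{t-1}/(n,q-\eps)_{2'}$;
\item[\textbf{(N5)}] $S=E_6^\eps(q)$ and $|N:P|=(q-\eps)_{2'}/(3,q-\eps)$.
\end{enumerate}
\end{thm}

\begin{thm}\label{Tori}
Let $F$ be a Frobenius endomorphism for an $\mathbb F_q$-structure on $\bG$, and let $p\nmid q$ be an odd prime dividing $|L|$. Let $e$ be the order of $q$ modulo $p$, and let $\bS$ be a Sylow $\Phi_e$-torus of $\bG$.
\begin{enumerate}[\rm(a)]
\item \cite{BM92,LS99} The group $N_L(\bS)/C_L(\bS)$ is generated by reflections of the cocharacter space of $\bS$, viewed over the $e$-th cyclotomic field.
\item \cite[Theorem 5.14]{Ma07} The group $N_L(\bS)$ contains the normaliser of a Sylow $p$-subgroup of $L$, except possibly when $p=3$ and $L$ is $G_2(q)$, or $\SL^\eps(3,q)$ with $(q-\eps)_3=3$.
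\end{enumerate}
\end{thm}

\section{Recovering $K(G)$ from a component}

For normal subgroups of $p'$-index, a form of the next lemma is \cite[Theorem 5.1]{Maz19}.

\begin{lem}\label{Normal}
If $N$ is a subnormal subgroup of $G$ of order divisible by $p$, then restriction induces an injection $K(G)/X(G)\to K(N)/X(N)$.
\end{lem}

\begin{proof}
We may assume that $N\trianglelefteq G$. Let $\chi\in K(G)$ restrict to $\lambda\in X(N)$. By (L1), $\lambda$ is $G$-invariant. Put $R:=P\cap N$. Then $G=NN_G(R)$, and $\lambda=\chi_R$ on $N_N(R)$. Hence
$$\mu(nx):=\lambda(n)\chi_R(x)\qquad(n\in N,\ x\in N_G(R))$$
is a well-defined character of $G$ extending $\chi_R$. As $N_G(P)\le N_G(R)$, we get $\chi=\mu$.
\end{proof}

\begin{lem}\label{Extend}
Let $N\trianglelefteq G$ with $p\nmid|G:N|$ and $\mathrm H^2(G/N,k^\times)=1$. Then every $G$-invariant $\chi\in K(N)$ is the restriction of an element of $K(G)$.
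\end{lem}

\begin{proof}
Since $N_G(P)/N_N(P)\cong G/N$, the invariant character $\chi_P$ extends to a character $\theta$ of $N_G(P)$. Let $V$ be the indecomposable module in the class $\chi$. The Brauer quotient of $V{\uparrow}^G$ at $P$ is $\chi_P{\uparrow}^{N_G(P)}$, which has $\theta$ as a direct summand. So the Green correspondent $U$ of $\theta$ is a summand of $V{\uparrow}^G$. By the Mackey formula, $U{\downarrow}_P$ is a sum of trivial and free modules. Its Brauer quotient is one-dimensional, so exactly one summand is trivial. Thus $[U]\in K(G)$, and it restricts to $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Red}]
(a) Let $V$ be indecomposable with class $\chi\in K(G)$. By Theorem~\ref{NR}, the restriction of $\chi$ to $HP$ is a character $\lambda$. For $1\ne Q\le P$, the group $N_G(Q)$ normalises $HQ$, so it fixes $\lambda|_{HQ}$ by (L1). Hence $\lambda|_H$ is invariant under $G_0=G$. The $\lambda|_H$-isotypic component of $V$ is then a non-zero direct summand, so it equals $V$. Thus $[G,H]$ acts trivially on $V$. Inflation is injective, so (a) follows.

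We may now assume that $G=G^*$, that is, $H$ is central.

(b) If $O_p(\oG)\ne1$, then $O_p(G)\ne1$ and we are done. Otherwise $G$ has two commuting components $E_1,E_2$ of order divisible by $p$. Let $Q_i$ be a Sylow $p$-subgroup of $E_i$, and let $\chi\in K(G)$. Then $\chi_{Q_1}=\chi_{Q_2}$ on $N_{E_1}(Q_1)$, and $\chi_{Q_2}$ is trivial on the perfect group $E_1$. So $\chi|_{E_1}=1$, and $\chi\in X(G)$ by Lemma~\ref{Normal}.

(c) As $X(E)=1$, the embedding is given by Lemma~\ref{Normal}. Conversely, take the indecomposable module of a class in $K(E)^G$. Extend it to $EH$ by letting the central subgroup $H$ act by scalars. The result is still $G$-invariant, and $G/EH\cong\oG/S$. Now apply Lemma~\ref{Extend}.
\end{proof}

By Lemma~\ref{SE}, part (b) applies to every group $G$ of $p$-rank at least $2$ for which $\oG$ is not almost simple.

\section{Covering groups and field automorphisms}

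\begin{lem}\label{Transfer}
Let $Y$ be a central $r$-subgroup of $\wS$, for a prime $r\neq p$. Let $M\le\wS$ have order divisible by $p$ and contain a Sylow $r$-subgroup. Then the map $K(\wS)\to X(Y)$ factors through $K(M)/X(M)$.
\end{lem}

\begin{proof}
Since $\wS$ is perfect, transfer gives $Y\le[M,M]$.
\end{proof}

\begin{lem}[\cite{CMN06}]\label{Def}
If $S$ has Lie rank at least $2$ in characteristic $p$, then $K(\wS)=1$.
\end{lem}

\begin{proof}
Here $\wS=L$ and $N_L(P)=PT$. The torus $T$ is generated by its intersections with the groups $O^{p'}(M)$, where $M$ runs over the minimal parabolic subgroups properly containing $PT$. Each $M$ normalises $O_p(M)\ne1$, so every $\chi_P$ is trivial on $T$.
\end{proof}

\begin{lem}\label{Field}
Let $O_{p'}(G)$ be central, and let $\oG$ be almost simple with socle $S$, where $p$ divides $|\oG:S|$.
\begin{enumerate}[\rm(a)]
\item If $S$ has Lie rank one in characteristic $p$, then $K(G)=X(G)$.
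\item If $S$ has cyclic Sylow $p$-subgroups, then $S$ is of Lie type in characteristic different from $p$, and $G$ contains an element $\phi$ of order $p$ inducing a field automorphism. The group $C:=C_L(\phi)$ has order divisible by $p$, and $\chi\mapsto\chi_{\langle\phi\rangle}|_C$ embeds $K(G)/X(G)$ in $X(C)$.
\end{enumerate}
\end{lem}

\begin{proof}
In (b), $p$ is odd and divides $|\Out(S)|$, so $S$ is of Lie type and is not $\PSL(2,p)$. Cyclicity shows that the characteristic is not $p$, that $p\nmid|Z(L)|$, and that $S$ is not of type $D_4$ or ${}^3D_4$ if $p=3$. No group in \eqref{Exc} satisfies the hypotheses of (b).

In both cases, therefore, the component $E$ of $G$ is a quotient of $L$ by a $p'$-group. By \cite[Theorem 2.5.12]{GLS}, the powers of the standard Frobenius map account for a Sylow $p$-subgroup of $\Out(S)$. After conjugating in $\Aut(S)$, we find $\phi\in G$ of order $p$ inducing such a power. Then $C:=C_L(\phi)$ equals $\bG^{F_0}$ with $F_0^p=F$, except that $C\cong\SL(2,q)$ when $p=2$ and $L=\SU(3,q)$.

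Restrict $\chi\in K(G)$ to $E\langle\phi\rangle$ and inflate it to $L\rtimes\langle\phi\rangle$. Suppose that $\chi_{\langle\phi\rangle}$ is trivial on $C$. In case (a) this is automatic, because $C$ is generated by $p$-elements. By Lemma~\ref{Normal} it suffices to prove that $\chi|_L=1$.

Let $Q\ne1$ be a $\phi$-invariant $p$-subgroup of $L$. Then $\chi_Q=\chi_{\langle\phi\rangle}=1$ on $N_C(Q)$. Hence $\chi_Q$ is trivial on every $\phi$-invariant $p'$-subgroup $O$ of $N_L(Q)$, because $O=[O,\phi]C_O(\phi)$.

In case (a), take for $Q$ the unipotent radical of a $\phi$-invariant Borel subgroup, and for $O$ a $\phi$-invariant torus of it. Then $N_L(Q)=QO$, so $\chi|_L=1$.

In case (b), let $Q$ be the subgroup of order $p$ in a $\phi$-invariant Sylow $p$-subgroup of $L$. Then $Q\le C$. By Burnside's theorem $C_L(Q)$ has a normal $p$-complement, so $\chi_Q$ is trivial on $C_L(Q)$. Centralisers of semisimple elements of $\bG$ are connected. So by Lang's theorem, generators of $Q$ which are conjugate in $L$ are conjugate in $C$. Thus $N_L(Q)=C_L(Q)N_C(Q)$, and again $\chi|_L=1$.
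\end{proof}

\section{Characteristic two: the quasi-simple groups}

\begin{prop}\label{QS2}
Let $p=2$ and let $S$ be non-abelian simple. Then $K(\wS)=1$, unless $S$ has Lie rank one in characteristic $2$, or $S=\PSL(2,q)$ with $q\equiv\pm3\pmod 8$, or $S=\fA_6$. In the last two cases $|K(\wS)|\le3$, and $K(\fA_6)=1$.
\end{prop}

\begin{proof}
The last sentence follows from Theorem~\ref{Kon}, since $|N_{\wS}(P):P|=3$ in those cases and $N_{\fA_6}(P)=P$. Theorem~\ref{Spor} covers the sporadic groups, and Lemma~\ref{Def} covers Lie type in characteristic $2$.

For $n\geq7$ we have $K(\fA_n)=1$ by Theorem~\ref{Kon}, and $\wS\ne S$ only if $n=7$. In that case apply Lemma~\ref{Transfer} to the preimage $M$ of $(\fA_4\times C_3).2$, for which $O_2(M)\ne1$.

Now let $S$ be of Lie type in odd characteristic, and outside case (N1). We first show that every $\chi\in K(S^\circ)$ is trivial. Outside (N2)--(N5) we have $S^\circ=S$ and $N_S(P)=P$, so there is nothing to prove.

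\textbf{(N2)} An element of order $3$ in $N_S(P)$ centralises an involution $u\in P$. It lies in the perfect factor of $C_S(u)\cong C_2\times\PSL(2,q)$. So $\chi_P$ is trivial on it, and $\chi_P=1$.

\textbf{(N3)} As $\PSp(4,3)\cong\PSU(4,2)$, we may assume that $(n,q)\ne(2,3)$. Let $B$ be the base group of $\SL(2,q)\wr\fS_n\le L$. Take $P=Q_8\wr R$, where $R$ is a Sylow $2$-subgroup of $\fS_n$. Each of the $t$ orbits of $R$ yields a diagonal element of order $3$ in $B$ normalising $P$. So $N_L(P)\le PB$ by Theorem~\ref{Kon}.

The group $PB$ normalises the non-central subgroup $Q:=Z(B)$. If $q>3$, then $B$ is perfect. If $q=3$, then each factor of $B$ lies in a perfect subgroup $\Sp(4,3)$ whose centre lies in $Q$ and is non-central in $L$. In either case $\chi_Q$ is trivial on $B$, so $\chi_P=1$.

\textbf{(N4), (N5)} Let $\bT$ be a maximal torus on which $F$ acts by $x\mapsto x^{\eps q}$, and put $T:=\bT^F$. Then $N_L(\bT)/T$ is the whole Weyl group. For each root $\alpha$ there is a root $\beta$ with $s_\alpha(\beta^\vee)=\beta^\vee+\alpha^\vee$. So the generators $\alpha^\vee(x)$ of $T$, where $x^{q-\eps}=1$, are commutators in $N_L(\bT)$. The group $Q:=O_2(T)$ is non-cyclic, hence non-central, and therefore $\chi_Q$ is trivial on $T$.

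Let $\bM\ge\bT$ be a Levi subgroup whose block sizes are the terms of the binary expansion of $n$ in case (N4), and of type $D_5$ in case (N5). By the order formulae, $\bM^F$ has odd index in $L$. So we may take $Q\le P\le\bM^F$. The group $C:=O_{2'}(Z(\bM)^F)$ lies in $T$. Its order is $((q-\eps)_{2'})^{t-1}$ in case (N4) and $(q-\eps)_{2'}$ in case (N5). Theorem~\ref{Kon} now gives $N_L(P)=P\times C$. Since $\chi_P=\chi_Q=1$ on $C$, we get $\chi=1$.

It remains to show that the map $K(\wS)\to X(Z_e)$ is trivial for $G_2(3)$, $\Omega(7,3)$ and $\PSU(4,3)$. In the first two cases, apply Lemma~\ref{Transfer} and Theorem~\ref{NR} to the preimage of a Borel subgroup, which is $2$-nilpotent of $2$-rank $2$.

For $\PSU(4,3)$, let $M$ be the preimage of the parabolic subgroup $3^4{:}\fA_6$. Theorem~\ref{Red} and the bound for $3.\fA_6$ give $|K(M):X(M)|\le3$. So the image of $K(\wS)$ in $X(Z_e)\cong C_3\times C_3$ has order at most $3$. This image is invariant under $\Out(S)\cong D_8$, which acts irreducibly \cite[Table 6.3.1]{GLS}. Hence it is trivial.
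\end{proof}

\section{Characteristic two: Proof of Theorem~\ref{Main}}

\begin{proof}[Proof of Theorem~\ref{Main}]
In $2$-rank one the assertions follow from \S3.2. So let the $2$-rank be at least $2$. If $G_0\ne G$, then $G_0=HN_G(P)$ by Theorem~\ref{SElist}. Theorem~\ref{Red}(b) gives $K(G_0)=X(G_0)$, which proves (a).

Assume now that $G=G_0$, as is the case in (b) and (c). By Theorem~\ref{Red} we may suppose that $H$ is central and that $\oG$ is almost simple, with socle $S$. Let $E$ be the component of $G$. If $K(\wS)=1$, then $K(G)=X(G)$. So we go through the exceptions of Proposition~\ref{QS2}.

\emph{Let $S$ have Lie rank one in characteristic $2$.} Then $|\oG:S|$ is even by Lemma~\ref{SE}, and $K(G)=X(G)$ by Lemma~\ref{Field}(a).

\emph{Let $S=\PSL(2,q)$ with $5<q\equiv\pm3\pmod8$.} Then $E=S$, and $K(E)$ embeds in $X(\fA_4)$. Suppose that $|\oG:S|$ is even. Since $q$ is not a square, $\oG$ contains $\PGL(2,q)$. No non-trivial character of $\fA_4$ is invariant under $\fS_4\le\PGL(2,q)$. So $K(E)^G=1$ and $K(G)=X(G)$.

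Suppose that the index is odd. Then $P$ is a four-group and $N_G(P)/C_G(P)\cong C_3$. By Lemma~\ref{Square}, a faithful character of this quotient defines an element of $K(G)$ of order $3$. It restricts non-trivially to $E$. This proves (b).

\emph{Let $S=\fA_6$.} The automorphisms of $\fA_6$ outside $M_{10}$ invert the centre of $3.\fA_6$ \cite{Atlas}. Indeed, this centre is the exterior square of a Sylow $3$-subgroup $\mathbb F_9$, on which both a generator of $\mathbb F_9^\times$ and the Frobenius map have determinant $-1$. Since $Z(E)\le Z(G)$, either $E=\fA_6$ and $K(G)=X(G)$, or $\oG\le M_{10}$.

It remains to prove (c), so let $\oG\cong\fA_6$ or $M_{10}$. Here $N_G(P)=P\times H$, so the map $K(G)\to X(H)$ is injective. We show that it is onto.

Centralisers of involutions in $\oG$ are $2$-groups. So the normaliser in $\oG$ of a non-trivial $2$-subgroup $Q$ is a $2$-group, unless $Q$ is a four-group, when it is $\fS_4$. Central extensions of these groups by a group of odd order split. Thus
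$$N_G(Q)=H\times O^{2'}(N_G(Q)).$$
Given $\lambda\in X(H)$, put $\chi_Q:=\lambda\times1$. Condition (L1) is clear. If $Q<R$, then $N_G(Q)\cap N_G(R)$ is the direct product of $H$ and a $2$-group, so (L2) holds too. Hence $K(G)\cong X(H)$.

Under this isomorphism, $X(G)$ corresponds to the characters which are trivial on $H\cap[G,G]$. So $|K(G):X(G)|=|H\cap[G,G]|$. This number divides $3$, by Theorem~\ref{Red}(c) and Proposition~\ref{QS2}. For the original group, it equals $|H\cap[G,G]:[G,H]|$.
\end{proof}

\section{Odd characteristic: the quasi-simple groups}

From now on $p$ is odd. The first lemma is known \cite{CMN09,CHM10,LM15b,Gr23}. We include a short proof, since we need the action of $\fS_n$.

\begin{lem}\label{Alt}
Let $S=\fA_n$ with $n>2p$. Then $K(\wS)=K(S)$. This group is trivial for $n\ge3p$ and has order $2$ for $2p+1<n<3p$. For $n=2p+1$ it is cyclic of order $4$, and $\fS_n$ acts on it by inversion.
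\end{lem}

\begin{proof}
Write $n=mp+t$ with $0\le t<p$. Let $Q\le P$ be generated by disjoint $p$-cycles $x_1,\dots,x_m$, and let $A_i\cong\fA_{n-p}$ fix the support of $x_i$ pointwise. The preimage of $A_i$ in $\wS=2.\fA_n$ is generated by $p$-elements and centralises an element of order $p$. So $K(\wS)=K(S)$.

The group $N:=N_S(Q)$ contains $N_S(P)$. It is the even part of $\Gamma:=(\mathrm{AGL}(1,p)\wr\fS_m)\times\fS_t$. Every $\chi_Q$ is trivial on $\Gamma_1:=\langle N\cap A_i\mid 1\le i\le m\rangle\trianglelefteq\Gamma$.

Let $g_i$ be a $(p-1)$-cycle normalising $\langle x_i\rangle$ and supported inside the support of $x_i$. Then $\Gamma$ is generated by the following odd permutations: the $g_i$, the $x_ig_i$, involutions exchanging two supports, and the transpositions of $\fS_t$. If $m\ge3$, all of them are congruent to $g_1$ modulo $\Gamma_1$, and $g_1^2\in\Gamma_1$. So $\Gamma_1=N$ and $K(S)=1$.

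If $m=2$, then $P=Q$, and the subgroups of order $p$ other than the $\langle x_i\rangle$ have their normalisers in $N$. Lemma~\ref{Square} gives $K(S)\cong X(N/\Gamma_1)$. For $t\ge2$, the group $\Gamma_1$ is the even part of $\mathrm{AGL}(1,p)^2\times\fS_t$, which has index $2$ in $N$. For $t=1$ we have $\Gamma/\Gamma_1\cong C_2\wr C_2$, and its even part is cyclic of order $4$.
\end{proof}

\begin{prop}\label{Cross}
Let $S=L/Z(L)$ be of Lie type in characteristic $r\ne p$, with non-cyclic Sylow $p$-subgroups. Then $K(S^\circ)=1$, unless
\begin{enumerate}[\rm(i)]
\item $p=3$ and $L=\SL^\eps(3,q)$ with $(q-\eps)_3=3$, or
\item $(p,L)$ is $(3,\SL(4,2))$, $(5,\Sp(8,2))$ or $(5,F_4(2))$.
\end{enumerate}
\end{prop}

\begin{proof}
Exclude these cases and let $\chi\in K(S^\circ)$. The groups $\Sz(q)$ and ${}^2G_2(q)$ have cyclic Sylow $p$-subgroups, and we postpone ${}^2F_4(q)$ to Step 3.

Let $e$ and $\bS$ be as in Theorem~\ref{Tori}, and put $N:=N_L(\bS)$. Choose an $F$-stable maximal torus $\bT\ge\bS$, with root system $\Sigma$ and cocharacter lattice $Y$. Then $F$ acts on $Y$ as $q\sigma$, with $\sigma$ of finite order. Through $\sigma$, the rational cocharacter space $V$ of $\bS$ is a vector space over the $e$-th cyclotomic field. Its dimension $a$ is the multiplicity of $\Phi_e$ in the order polynomial of $L$. As $P$ is not cyclic, $a\ge2$ \cite[\S4.10]{GLS}.

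A subspace $U\le V$ corresponds to an $F$-stable subtorus $\bS_U\le\bS$. The roots of the Levi subgroup $\bM_U:=C_{\bG}(\bS_U)$ are those vanishing on $U$. Put
$$D_U:=[\bM_U,\bM_U]^F,\qquad Q_U:=O_p(\bS_U^F),\qquad\chi_U:=\chi_{Q_U}.$$
Then $\bM_U^F=\bT^FD_U$. The group $D_U$ is a direct product of simply connected groups of Lie type, which we call its \emph{factors}. The group $Q_U$ is homocyclic of rank $\dim U$ and exponent $\Phi_e(q)_p$.

For $\chi_U$ to be defined, $Q_U$ must be non-central. We shall use only non-zero $U$, of codimension at most $1$, or at most $3$ when $q=2$. If $p$ divides $|Z(L)|$, then $O_p(Z(L))$ is cyclic, and $L$ is of type $A^\eps$ or $E_6^\eps$ with $a$ equal to its rank. For $\SL^\eps(3,q)$ we then have $|Q_U|\ge9$, because (i) is excluded. Otherwise $a\ge4$, and $a\ge5$ if $q=2$, so $Q_U$ is non-cyclic. Thus $Q_U$ is always non-central.

Finally, the $\sigma$-orbit of a root spans a cyclic $\mathbb Q[\sigma]$-module. So the common kernel of this orbit on $V$ has codimension at most one.

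\smallskip
\emph{Step 1. The group $N$ is generated by the groups $N\cap D_U$, where $U$ runs over the hyperplanes of $V$.}

Every root is a root of some $\bM_U$ with $U$ a hyperplane. As $\bG$ is simply connected, the coroots span $Y$. So $Y$ is the sum of the cocharacter lattices of the tori $\bT\cap[\bM_U,\bM_U]$. The isomorphism $\bT^F\cong Y/(F-1)Y$ is natural for subtori. Hence $\bT^F$ is generated by the groups $\bT^F\cap D_U$.

Next, $C_L(\bS)=\bT^FD_V$, and $D_V\le D_U$ for all $U$. An element of $N$ inducing a reflection with hyperplane $U$ lies in $N\cap\bM_U^F=\bT^F(N\cap D_U)$. The claim now follows from Theorem~\ref{Tori}(a).

\smallskip
\emph{Step 2. If $U$ is a hyperplane, then $\chi_U$ is trivial on each factor $D$ of $D_U$.}

We may assume that $D$ is not perfect. By \eqref{Small}, it is $\SL(2,2)$, $\SL(2,3)$, $\SU(3,2)$ or $\Sp(4,2)$. So $q\le3$, and the root system of $D$ is irreducible and $\sigma$-stable.

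We use the following \emph{enlargement}. Let $D$ be a non-perfect factor of $D_W$, where $\dim W\ge2$, and let $\Psi$ be its root system. As $\Sigma$ is irreducible, some root $\beta\notin\Psi$ is not orthogonal to $\Psi$. This root does not vanish on $W$, since $\Psi$ is a component of the root system of $\bM_W$. Let $W'$ be the hyperplane of $W$ on which the orbit of $\beta$ vanishes. Then $D$ lies in a factor $D'$ of $D_{W'}$ of larger rank, and $\chi_W=\chi_{W'}$ on $D$.

If the roots of $D$ vanish on $V$, then $D$ is a factor of $D_V$, and $\chi_U=\chi_V$ on $D$. Enlarging with $W=V$ replaces $(U,D)$ by a new pair in which the roots of $D$ do not all vanish on $V$. We may therefore assume this from the start. Then $\Phi_e$ divides the order polynomial of $D$, and it does so exactly once because $U$ is a hyperplane. So $q=2$, and there are two cases.

\emph{Case $p=5$, $D=\Sp(4,2)$.} If $a\ge3$, one enlargement gives a perfect factor. If $a=2$, then $L$ is $\Sp(8,2)$, $\Sp(10,2)$ or $F_4(2)$, because $\Sigma$ contains a subsystem $B_2$. Only $\Sp(10,2)$ is not excluded. There, a group $\bM_U^F\neq\bM_V^F$ is $\GU(1,4)\times\Sp(6,2)$ or $\GU(2,4)\times\Sp(2,2)$. So this case does not occur.

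\emph{Case $p=3$, $D=\SL(2,2)$.} Suppose first that $a\ge3$, and enlarge $D$ to $D'$. We are done if $D'$ is perfect. We are also done if $D'=\SU(3,2)$, since $D$ is generated by involutions and these lie in $[D',D']$. So let $D'=\Sp(4,2)$. If $a\ge4$, a second enlargement gives a perfect factor.

If $a=3$, then $L=\Sp(6,2)$ and $\sigma=-1$. A factor belonging to a short root can be enlarged to $\SU(3,2)$, so the claim holds for such factors. Hence the relevant character of $D'\cong\fS_6$ is trivial on a short root element. Such elements are odd permutations, so the character is trivial on $D'$.

Suppose now that $a=2$. Then $L$ is $\SL(5,2)$ or ${}^3D_4(2)$, since $\SL(4,2)$ is excluded. For $\SL(5,2)$, a group $\bM_U^F\ne\bM_V^F$ is $\GL(1,4)\times\GL(3,2)$ or $\GL(2,4)$, so the case does not occur. For ${}^3D_4(2)$ we may take $-\sigma$ to be a triality. The roots it fixes include those of $D$ and form a system $A_2$. So $D$ lies in a subgroup $\SU(3,2)$ whose centre $R\cong C_3$ lies in $\bT^F$. Then $\chi_U=\chi_R=1$ on $D$.

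\smallskip
\emph{Step 3. Conclusion.}

Since $\chi_V=\chi_U$ on $N\cap D_U$, Steps 1 and 2 show that $\chi_V$ is trivial on $N$. By Theorem~\ref{Tori}(b) we get $\chi=1$, unless $p=3$ and $L=G_2(q)$.

Now let $L={}^2F_4(q)$ with $q\ge8$. We use its local structure as given in \cite{Ma91}. The prime $p$ divides one of the numbers $m=q\pm1$, $q\pm\sqrt{2q}+1$, and there is a maximal torus $T\cong C_m\times C_m$. Put $N:=N_L(T)$ and $Q:=O_p(T)$. The group $N/T$ contains $-1$, and it is generated by reflections, each of which centralises a subgroup $R\le Q$ of order $p$.

As $|T|$ is odd, $T\le[N,N]$. Moreover $C_L(R)=T\,O^{2'}(C_L(R))$. The second factor is perfect, being a product of groups of Lie type over fields with at least $8$ elements. So $\chi_R$ is trivial on $C_L(R)$, and hence $\chi_Q$ is trivial on $N$. For $p\ne3$ we have $P=Q$ and $N_L(P)=N$, so $\chi=1$.

Finally let $p=3$, and let $L$ be $G_2(q)$ or ${}^2F_4(q)$. Let $T$ be the maximal torus $C_{q-\eps}\times C_{q-\eps}$ used above, where $q\equiv\eps\pmod 3$. We may choose $P$ so that $R:=Z(P)$, of order $3$, lies in $T$. The group $C_L(R)\cong\SL^\eps(3,q)$ is perfect \cite[Table 4.7.3A]{GLS}. Together with an element of $N$ inverting $T$, it generates $N_L(R)$. So $\chi_R=1$, and $\chi=1$.
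\end{proof}

\begin{prop}\label{QSodd}
Let $S$ be simple with non-cyclic Sylow $p$-subgroups, and suppose that $K(\wS)\ne1$. Then $(p,S)$ occurs in Theorem~\ref{SElist} or in Theorem~\ref{Odd}(a), (b) or (d).
\end{prop}

\begin{proof}
Recall that $\PSL(4,2)\cong\fA_8$ and $\PSU(4,2)\cong\PSp(4,3)$. By Theorem~\ref{Spor}, Lemmas~\ref{Def} and \ref{Alt} and Proposition~\ref{Cross}, only groups in \eqref{Exc} remain. From their orders, the pairs still to be considered are the following, and for each we must show that $K(\wS)\to X(Z_e)$ is trivial.

\emph{$p=3$ and $S=\Sp(6,2)$, $\PSU(6,2)$, $\Omega^+(8,2)$, $F_4(2)$, ${}^2E_6(2)$ or $G_2(4)$.} Let $M$ be the preimage of a parabolic subgroup belonging to two non-adjacent nodes, or of a Borel subgroup if $S=G_2(4)$. Then $M$ has $3$-rank at least $2$. The group $M/O_{3'}(M)$ has two commuting non-trivial normal subgroups, so it is not almost simple. Thus $K(M)=X(M)$, and Lemma~\ref{Transfer} applies.

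\emph{$p=5$ and $S=G_2(4)$.} The two factors of the subgroup $\SL(2,4)\times\SL(2,4)$ between them meet both classes of involutions. One of these classes lifts to elements of order $4$ in $2.S$ \cite{Atlas}. So one factor lifts to $\SL(2,5)$. This perfect group contains $Z_e$ and centralises an element of order $5$.

\emph{$p=5$ and $S=\Omega^+(8,2)$.} One double cover of $S$ is the derived group of the Weyl group $W(E_8)$. A regular element of order $5$ in $W(E_8)$ has centraliser $G_{16}\cong C_5\times\SL(2,5)$ \cite{Sp74}, and the second factor contains $-1$. So the character of $Z_e$ belonging to this cover is not in the image of $K(\wS)$. Triality permutes the three non-trivial characters of $Z_e$ transitively, so the image is trivial.

\emph{$p=7$ and $S={}^2E_6(2)$.} The cover $2^2.S$ is the centraliser in the Monster of a four-group $Y$ of $2A$-involutions. Such a four-group lies in the subgroup $C_7\times He$, with $C_{He}(Y)=2^2.\PSL(3,4)$ perfect \cite{Atlas}. So $Z_e$ lies in a perfect subgroup of $\wS$ centralising an element of order $7$.
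\end{proof}

\section{Odd characteristic: Proof of Theorem~\ref{Odd}}

\begin{proof}[Proof of Theorem~\ref{Odd}]
By \S3.2 and Theorem~\ref{Red}, we may assume that the $p$-rank is at least $2$, that $O_{p'}(G)$ is central, and that $\oG$ is almost simple with socle $S$. Let $E$ be the component of $G$.

\smallskip
\emph{Suppose that $S$ has cyclic Sylow $p$-subgroups.} Then $p$ divides $|\oG:S|$. By Lemma~\ref{Field}(b), $K(G)/X(G)$ embeds in $X(C)$, where $C=C_L(\phi)$ has non-trivial cyclic Sylow $p$-subgroups. If $C$ is not perfect, then by \eqref{Small} the pair $(p,C)$ is one of
\begin{gather*}
(3,\SL(2,2)),\quad(5,\Sz(2)),\\
(5,\Sp(4,2)),\quad(7,G_2(2)),\quad(13,{}^2F_4(2)),\quad(7,{}^2G_2(3)).
\end{gather*}
The first two give $\oG=\Aut(\PSL(2,8))$ and $\oG=\Aut(\Sz(32))$, which Theorem~\ref{SElist} excludes. The other four give case (c), with $|X(C)|=2,2,2,3$.

We show that every $\theta\in X(C)$ occurs. Consider $J:=S\rtimes\langle\phi\rangle$. A Sylow $p$-subgroup $Q$ of $C$ has order $p$ and is self-centralising in $C$. So $\theta|_{N_C(Q)}$ extends to a character $\psi$ of $N_J(Q)$ which factors through $\Aut(Q)$.

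Let $R\neq1$ be a $p$-subgroup of $J$. If $R\cap S\ne1$, then up to conjugacy $\Omega_1(R\cap S)=Q$, and we put $\chi_R:=\psi|_{N_J(R)}$. Otherwise $R$ is conjugate to $\langle\phi\rangle$ by \cite[Proposition 4.9.1]{GLS}, and we put $\chi_{\langle\phi\rangle}:=1\times\theta$ on $N_J(\langle\phi\rangle)=\langle\phi\rangle\times C$. We extend these definitions by (L1).

Condition (L2) needs checking only for $\langle\phi\rangle<R$. After conjugating in $C$, we have $\Omega_1(R\cap S)=Q$. The common normaliser then lies in $\langle\phi\rangle\times N_C(Q)$, where the two characters agree. So $K(J)\cong X(C)$.

Either $\oG=J$, or $\oG=\Aut(\Sp(4,32))$ contains $J$ with index $2$. In the latter case $|K(J)|=2$, so Lemma~\ref{Extend} applies. Inflation to $G$ completes case (c).

\smallskip
\emph{Suppose that $p=3$ and $S=\PSL^\eps(3,q)$ with $(q-\eps)_3=3$.} A Sylow $3$-subgroup $R$ of $S$ is $C_3\times C_3$, with normaliser $R\rtimes Q_8$ in $S$ and $R\rtimes\SL(2,3)$ in $\PGL^\eps(3,q)$. Moreover $q$ is not a cube.

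If $3$ divides $|\oG:S|$, then $\oG\ge\PGL^\eps(3,q)$. We have $E=S$. For $q=4$, this is because $Z(E)\le Z(G)$, while a diagonal automorphism acts without fixed points on $Z_e$ \cite[Table 6.3.1]{GLS}. No non-trivial character of $Q_8$ is invariant under $\SL(2,3)$. So $K(E)^G=1$ and $K(G)=X(G)$.

Otherwise $q\ne4$ by Lemma~\ref{SE} and Theorem~\ref{SElist}, so again $E=S$. The group $A:=N_G(P)/C_G(P)$ is a $2$-subgroup of $\GL(2,3)$ containing $Q_8$. So it is $Q_8$ or $SD_{16}$, and $K(G)/X(G)$ embeds in $X(Q_8)^A$, which is $(\IZ/2\IZ)^2$ or $\IZ/2\IZ$ respectively.

Equality follows from Lemma~\ref{Square}. Indeed, all characters of $Q_8$ are trivial on the stabilisers of the subgroups of order $3$. So is the character of $SD_{16}$ with kernel $D_8$, and it is non-trivial on $Q_8$. This gives case (b).

\smallskip
\emph{Consider the remaining groups.} Suppose that $S$ has a strongly $p$-embedded subgroup. Then $p$ divides $|\oG:S|$ by Lemma~\ref{SE}. So by Theorem~\ref{SElist}, $S$ has Lie rank one in characteristic $p$, and $K(G)=X(G)$ by Lemma~\ref{Field}(a).

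Otherwise, by Proposition~\ref{QSodd}, either $K(\wS)=1$ and so $K(G)=X(G)$, or $S$ is as in (a) or (d). In these two cases $\oG/S$ is a $p'$-subgroup of $\fS_3$, so $\mathrm H^2(\oG/S,k^\times)=1$. Theorem~\ref{Red}(c) gives $K(G)/X(G)\cong K(E)^G$. This is (d), and together with Lemma~\ref{Alt} it gives (a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Rank}]
All groups in Theorem~\ref{Main}(b),(c) and Theorem~\ref{Odd}(a)--(d) have $p$-rank $2$, except those with $p=3$ and $S=J_3$. For these we have $E=J_3$, and $K(E)^G\cong\IZ/2\IZ$ by Theorem~\ref{Spor}.
\end{proof}

\end{document}
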